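# Quadratic Schrödinger equations with a large potential in three dimensions: critical data, sharp decay, bound states, and blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu=(-\Delta+V)u+u^2$ on $\mathbb R^3$ with a large real potential. We prove global existence and scattering under scale-invariant size conditions: $V\in L^{3/2,1}$, and $u_0\in L^2$ small in $L^{3/2,\infty}$. For $V\in L^1\cap L^2$ and small $u_0\in L^1\cap H^2$ we obtain the optimal decay rate $t^{-3/2}$. We also describe all small solutions when nonresonant bound states are present. Finally, we show that for the nonlinearity $|u|^2$ small localized solutions blow up in finite time, including when $V=0$.

## 1. Introduction

Let $H=-\Delta+V$ on $\mathbb R^3$, with $V$ real, and consider
$$i\partial_tu=Hu+u^2,\qquad u(0)=u_0. \tag{1.1}$$
The substitution $u\mapsto-\bar u$ gives the sign convention of [PS]. The symmetry $u(t)\mapsto\bar u(-t)$ reverses time, so we consider only $t\ge0$.

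### Known results

**With a potential.** Pusateri and Soffer [PS, Theorem 1.1] assume that:

- $H$ has no eigenvalues or resonances;
- $V\in H^{2000}$ and $(1+|x|)^{210}\partial^\alpha V\in L^1$ for $|\alpha|\le210$;
- $u_0$ is small in $H^{2000}$, and its distorted Fourier transform is small in $H^2$.

They prove global existence, scattering, a uniform $H^{2000}$ bound, and $\|u(t)\|_\infty\lesssim t^{-1-\alpha}$ for some $\alpha\in(0,1/4)$. To my knowledge this is still the best result for (1.1) with large $V$. Léger [L] treated small potentials, and Germain, Hani and Walsh [GHW] treated the nonresonant nonlinearity $\bar u^2$.

**Without a potential.** Hayashi, Mizumachi and Naumkin [HMN] proved $t^{-3/2}$ decay for small $u_0\in H^3$ with $(1+|x|^2)u_0$ small in $H^1$. Scattering in other weighted spaces is proved in [GMS, KMM]. Recently Bejenaru, Borges and Chan [BBC] used trilinear restriction theory to prove scattering for $c_1u^2+c_2\bar u^2$ with data small in the critical space $\dot H^{-1/2}$.

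**The nonlinearity $|u|^2$.** For $V=0$, small localized solutions exist almost globally [GH], and blow-up is known for certain slowly decaying data [II]. Global existence for small, smooth, localized data is listed as open in both [PS] and [BBC].

### New results

We always assume:

**(R)** $V\in L^{3/2,1}(\mathbb R^3)$ is real, and $H$ has no eigenvalue or resonance in $[0,\infty)$. That is, for $\lambda\ge0$ the equation $\psi+(-\Delta-\lambda\pm i0)^{-1}V\psi=0$ has no nonzero solution with $(1+|x|)^{-s}\psi\in L^2$ for all $s>1/2$.

No smallness or differentiability of $V$ is assumed. The Lorentz space $L^{3/2,1}$ contains every $V$ with $|V|\lesssim(1+|x|)^{-2-\delta}$, $\delta>0$. Below, $\varepsilon_0>0$ depends only on $V$.

**Theorem 1 (sharp decay).** Let $V\in L^1\cap L^2$ satisfy (R), and suppose $H$ has no eigenvalues. If $\varepsilon=\|u_0\|_{1}+\|u_0\|_{H^2}\le\varepsilon_0$, then the solution of (1.1) is global, scatters in $H^2$, and satisfies
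$$\|u(t)\|_{H^2}+(1+t)^{3/2}\|u(t)\|_\infty\lesssim\varepsilon .$$
If $u_0\neq0$, then $\liminf_{t\to\infty}t^{3/2}\|u(t)\|_\infty>0$. If in addition $V,u_0\in H^N$ for an even $N\ge2$, then $\|u(t)\|_{H^N}\lesssim_N\|u_0\|_{H^N}$.

**Theorem 2 (critical data and potentials).** Let $V$ satisfy (R), and suppose $H$ has no eigenvalues. Let $u_0\in L^2$, of any size, satisfy $\varepsilon=\|u_0\|_{L^{3/2,\infty}}\le\varepsilon_0$. Then the solution of (1.1) is global and
$$\int_0^\infty\|u(t)^2\|_2\,dt\lesssim\varepsilon\|u_0\|_2 .$$
In particular, $\|u(t)\|_2\le2\|u_0\|_2$ and $e^{itH}u(t)$ converges in $L^2$.

**Theorem 3 (bound states).** Let $V\in L^2$ satisfy (R). Let $E=(E_1,\dots,E_n)$ list the negative eigenvalues of $H$, with real orthonormal eigenfunctions $\varphi_j$. Assume
$$m\cdot E\ne E_k\quad\text{for all }k\text{ and all }m\in\mathbb N_0^n\text{ with }|m|\ge2. \tag{1.2}$$
Then there is a holomorphic map $\Phi(z)=\sum z_j\varphi_j+O(|z|^2)$ from a ball in $\mathbb C^n$ to $L^1\cap H^2$ such that $\Phi(e^{-itE}z)$ solves the equation in (1.1). Here $e^{-itE}z=(e^{-itE_j}z_j)_j$.

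If $\|u_0\|_1+\|u_0\|_2\le\varepsilon_0$, then the solution is global, and there are $z_+\in\mathbb C^n$ and $v_+\in L^2$, orthogonal to all $\varphi_j$, such that
$$\|u(t)-\Phi(e^{-itE}z_+)-e^{-itH}v_+\|_2\to0 .$$

Condition (1.2) amounts to finitely many conditions, and it is automatic when $n=1$.

**Theorem 4 (blow-up for $|u|^2$).** Let $V$ be as in Theorem 1; $V=0$ is allowed. Let $0\ne f\in L^1\cap L^2$. For all sufficiently small $\varepsilon>0$, the solution of
$$i\partial_tu=Hu+|u|^2,\qquad u(0)=\varepsilon f \tag{1.3}$$
blows up in $L^2$ at a time $T^*\le\exp(C\varepsilon^{-2})$, where $C=C(f,V)$.

### Comparison

Theorem 1 contains the main theorem of [PS] and raises $\alpha$ to the optimal value $1/2$. Indeed, the data of [PS] are images under the wave operator of functions that are small in $(1+|x|^2)^{-1}L^2\subset L^1$. For their potentials the wave operator is bounded on $L^1$ [Y].

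For $V=0$, Theorem 2 and [BBC] are not comparable. For example, $\varepsilon|x|^{-2}\mathbf 1_{1<|x|<R}$ has $L^{3/2,\infty}$ norm $O(\varepsilon)$ but $\dot H^{-1/2}$ norm of order $\varepsilon\sqrt{\log R}$. On the other hand, I do not treat general $\dot H^{-1/2}$ data or the term $\bar u^2$.

The exponent $3/2$ for the data in Theorem 2 is optimal (Remark 6.1). Theorem 4 answers the question about $|u|^2$ in the negative. I do not prove a matching lower bound for $T^*$.

### Method

Call $e^{i\theta\Delta}g$, with $\theta\ge0$, a wave of *age* $\theta$. The product of waves of ages $\theta_1,\theta_2$ is a wave of age $\theta_1\theta_2/(\theta_1+\theta_2)$, and the source $Vu$ emits waves of age zero. Superpositions of waves of all nonnegative ages therefore form a class preserved by (1.1).

The product formula is the classical rule for multiplying Gaussians. Its equal-age case is the phase doubling exploited in [HMN, KMM]. With it, the critical estimates resemble Weissler's for the semilinear heat equation [W]. Theorem 3 also uses Poincaré's linearization series and a modulation argument in the tradition of [SW].

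Theorem 4 uses the test function method, applied to Schrödinger equations in [IW, II], with a new test function. The use of a positive zero-energy solution is borrowed from work on wave equations [YZ].

## 2. Preliminaries

Write $\langle t\rangle=1+t$ and $\|g\|_\cap=\|g\|_1+\|g\|_2$. Let $U_0(t)=e^{it\Delta}$ and $U(t)=e^{-itH}P_c$, where $P_c$ is the orthogonal projection off the eigenfunctions. Implicit constants may depend on $V$, but not on the length of a time interval.

The form domain of $H$ is $H^1$, so $e^{-itH}$ and $P_c$ are uniformly bounded on $H^{\pm1}$. If $V\in L^2$, the operator domain is $H^2$, and they are also uniformly bounded on $H^2$.

**Linear estimates.** Beceanu and Goldberg [BG, Theorem 1] prove that, under (R), $I-P_c$ has finite rank and
$$\|U(t)g\|_{p}\lesssim|t|^{-3(1/2-1/p)}\|g\|_{p'},\qquad 2\le p\le\infty. \tag{2.1}$$
They state $p=\infty$, and the other cases follow by interpolation. By Keel and Tao [KT], (2.1) implies
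$$\|U(t)g\|_{L^2_tL^6_x}+\|U(t)g\|_{L^{8/3}_tL^4_x}\lesssim\|g\|_2. \tag{2.2}$$

**Local theory.** We have $\|u^2\|_{L^1(0,T;L^2)}\le T^{1/4}\|u\|^2_{L^{8/3}L^4}$. For $u_0\in L^2$, the usual contraction therefore gives a unique maximal solution of (1.1) or (1.3) in $C([0,T^*);L^2)\cap L^{8/3}_{\rm loc}L^4$. It also lies in $L^2_{\rm loc}L^6$. If $T^*<\infty$, then $\|u(t)\|_2\to\infty$ as $t\to T^*$. If $H$ has no eigenvalues, then $T^*>c\|u_0\|_2^{-4}$ and
$$\|u(t)-e^{-itH}u_0\|_2\lesssim t^{1/4}\|u_0\|_2^2\qquad(t\le c\|u_0\|_2^{-4}). \tag{2.3}$$

**Duhamel formulas.** Let $v$ be the mild solution of $i\partial_tv=Hv+G$ with $v(0)=v_0\in L^2$ and $G\in L^1L^2$. Then
$$v(t)=U_0(t)v_0-i\int_0^tU_0(t-s)(Vv+G)(s)\,ds. \tag{2.4}$$
Also, for $g\in L^2$,
$$U(\tau)U_0(\theta)g=U(\tau+\theta)g+i\int_0^\theta U(\tau+\theta-\sigma)VU_0(\sigma)g\,d\sigma. \tag{2.5}$$
Both identities hold in $H^{-1}$. They are standard for $H^1$ data and sources. They extend by density, using (2.2) and $V:L^6\to L^{6/5}\subset H^{-1}$.

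**Linear asymptotics.** Let $V$ be as in Theorem 1. For each $f\in L^2$ there is $f^\sharp$ with $\|f^\sharp\|_2=\|f\|_2$ and
$$\big\|e^{-itH}f-t^{-3/2}e^{i|x|^2/4t}f^\sharp(x/t)\big\|_2\to0\qquad(t\to\infty). \tag{2.6}$$
Indeed, $\|Ve^{-itH}f\|_2\lesssim t^{-3/2}$ when $f\in L^1\cap L^2$, so $U_0(-t)e^{-itH}f$ converges. By density it converges for all $f\in L^2$. The usual asymptotics of $U_0(t)$ then give (2.6).

**Lorentz spaces.** We use Hölder's inequality in weak $L^p$ spaces. We also use the Hardy–Littlewood–Sobolev inequality (HLS): convolution with $t_+^{-\gamma}$ maps $L^p\to L^q$ and $L^{p,\infty}\to L^{q,\infty}$ when $1<p<q<\infty$ and $1/q=1/p+\gamma-1$. In continuity arguments, $L^{4/3,\infty}$ carries an equivalent norm.

## 3. The product of two waves

**Lemma 3.1.** Let $g_1,g_2\in L^1\cap L^2$, with $a_j=\|g_j\|_1$ and $b_j=\|g_j\|_2$. Let $\theta_1,\theta_2\ge0$, not both zero, and set $P=U_0(\theta_1)g_1\cdot U_0(\theta_2)g_2$. Then
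$$P=U_0(\theta_3)g_3,\qquad\theta_3=\frac{\theta_1\theta_2}{\theta_1+\theta_2}\ge\tfrac12\min(\theta_1,\theta_2),$$
where
$$\|g_3\|_1\le(\theta_1+\theta_2)^{-3/2}a_1a_2,\qquad \|g_3\|_2=\|P\|_2\le\min(\theta_1^{-3/2}a_1b_2,\ \theta_2^{-3/2}a_2b_1).$$
Moreover, $\|P\|_1\le b_1b_2$.

*Proof.* Let $K_\theta(x)=(4\pi i\theta)^{-3/2}e^{i|x|^2/4\theta}$. For $\theta_1,\theta_2>0$, completing the square gives
$$K_{\theta_1}(x-y_1)K_{\theta_2}(x-y_2)=K_{\theta_1+\theta_2}(y_1-y_2)\,K_{\theta_3}(x-y),\qquad y=\frac{\theta_2y_1+\theta_1y_2}{\theta_1+\theta_2}.$$
The change of variables $(y_1,y_2)\mapsto(y,w)$, with $w=y_1-y_2$, preserves measure. Hence $P=U_0(\theta_3)g_3$ with
$$g_3(y)=\int K_{\theta_1+\theta_2}(w)\,g_1(y_1)g_2(y_2)\,dw,$$
and the bound for $\|g_3\|_1$ follows. If one age is zero, take $g_3=P$. The remaining bounds follow from unitarity, Hölder's inequality and the free dispersive estimate. ∎

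## 4. Proof of Theorem 1

Put $w_t(\theta)=\max(1,\langle t\rangle/\langle\theta\rangle)^{3/2}$ and define
$$|f|_t=\inf\Big\{\sum_jw_t(\theta_j)\|g_j\|_\cap:\ f=\sum_jU_0(\theta_j)g_j,\ \theta_j\ge0\Big\},$$
where the sums are countable. These are equivalent norms on one Banach space $Z$, with $L^1\cap L^2\subset Z\subset L^2$, and they depend continuously on $t$. Schwartz functions are dense in $Z$, so $U_0(\tau)$, $\tau\ge0$, is a strongly continuous semigroup on $Z$.

**Lemma 4.1.** For $0\le s\le t$:

1. $|U_0(t-s)f|_t\le|f|_s$.
2. $|f^2|_t\lesssim\big(\langle t\rangle^{-3/2}|f|_t+\|f\|_\infty\big)|f|_t$.
3. If $t-s\ge1$, then $\|U(t-s)f\|_\infty\lesssim\langle t\rangle^{-3/2}|f|_s$.

*Proof.* Part 1 follows from $w_t(\theta+t-s)\le w_s(\theta)$.

For part 2, choose a representation of $f$ with sum at most $2|f|_t$. Let $q$ be the sum of its terms with $\theta_j<1$. Then $f^2-q^2$ is the sum of the products in which at least one age is at least $1$. For such a pair, say with $\theta_1\le\theta_2$ and $\theta_2\ge1$, Lemma 3.1 gives
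$$|P|_t\lesssim w_t(\theta_1)\,\theta_2^{-3/2}\|g_1\|_\cap\|g_2\|_\cap\lesssim\langle t\rangle^{-3/2}w_t(\theta_1)w_t(\theta_2)\|g_1\|_\cap\|g_2\|_\cap .$$
Thus $|f^2-q^2|_t\lesssim\langle t\rangle^{-3/2}|f|_t^2$. Next, $\|q\|_2+\|f-q\|_\infty\lesssim\langle t\rangle^{-3/2}|f|_t$. Regarding $q^2$ as a wave of age zero, we get
$$|q^2|_t\le\langle t\rangle^{3/2}\|q\|_2(\|q\|_2+\|q\|_\infty)\lesssim|f|_t\big(\langle t\rangle^{-3/2}|f|_t+\|f\|_\infty\big).$$

For part 3, note that $V\in L^1\cap L^2$ implies $\|VU_0(\sigma)g\|_1\lesssim\langle\sigma\rangle^{-3/2}\|g\|_\cap$. With $\tau=t-s\ge1$, (2.5) and (2.1) give
$$\|U(\tau)U_0(\theta)g\|_\infty\lesssim\langle\tau+\theta\rangle^{-3/2}\|g\|_\cap\le\langle t\rangle^{-3/2}w_s(\theta)\|g\|_\cap .$$
Now sum over a representation of $f$. ∎

Since $H^2$ is an algebra, the solution stays in $C_tH^2$ as long as its $H^2$ norm is bounded. On that interval $Vu+u^2\in C_t(L^1\cap L^2)$, so $u\in C_tZ$ by (2.4). The following quantities are therefore continuous in $T$:
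$$A=\sup_{t\le T}|u(t)|_t,\qquad B=\sup_{t\le T}\langle t\rangle^{3/2}\|u(t)\|_\infty,\qquad S=\sup_{t\le T}\|u(t)\|_{H^2}.$$
Lemma 4.1(2) and the inequality $\|u^2\|_{H^2}\lesssim\|u\|_\infty\|u\|_{H^2}$ give
$$|u(s)^2|_s\lesssim\langle s\rangle^{-3/2}A(A+B),\qquad\|u(s)^2\|_{H^2}\lesssim\langle s\rangle^{-3/2}BS. \tag{4.1}$$

First use $u(t)=U(t)u_0-i\int_0^tU(t-s)u(s)^2ds$. To estimate the $L^\infty$ norm, apply Lemma 4.1(3) for $s\le t-1$ and $H^2\subset L^\infty$ for $s>t-1$. This gives
$$B+S\lesssim\varepsilon+(A+B+S)^2 .$$
Next use (2.4), Lemma 4.1(1), and $\|Vu\|_\cap\le\|V\|_\cap\|u\|_\infty$:
$$A\lesssim\varepsilon+B\sup_t\int_0^t\frac{\langle t\rangle^{3/2}}{\langle t-s\rangle^{3/2}\langle s\rangle^{3/2}}\,ds+A(A+B)\lesssim\varepsilon+B+A(A+B).$$
Substituting the bound for $B$, we obtain $A+B+S\lesssim\varepsilon+(A+B+S)^2$. By continuity, $A+B+S\lesssim\varepsilon$ and the solution is global. Scattering in $H^2$ follows from (4.1).

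The limit $u_+=\lim e^{itH}u(t)$ satisfies $\|u_+\|_2\ge\|u_0\|_2\exp(-\int_0^\infty\|u\|_\infty dt)$. If $u_0\ne0$, then (2.6) gives $\|u(t)\|_{L^2(|x|\le Kt)}\ge c>0$ for some $K$ and all large $t$. This proves the lower bound on $\|u(t)\|_\infty$.

Finally, if $V\in H^N$ with $N$ even, then $\|g\|_{H^N}\approx\|(H+1)^{N/2}g\|_2$. Hence
$$\|u(t)\|_{H^N}\lesssim\|u_0\|_{H^N}+\int_0^t\|u\|_\infty\|u\|_{H^N}\,ds,$$
and Gronwall's inequality completes the proof. ∎

## 5. Scale-invariant estimates

In this section $V$ only satisfies (R), and negative eigenvalues are allowed. For $g\in L^1\cap L^2$ put
$$[g]=\|g\|_1^{2/3}\|g\|_2^{1/3}\ \ge\ \|g\|_{6/5}\ \gtrsim\ \|g\|_{H^{-1}} .$$
Define
$$\|f\|_X=\inf\Big\{\sum_j[g_j]:\ f=\sum_jU_0(\theta_j)g_j\text{ in }H^{-1},\ \theta_j\ge0\Big\}.$$
Define $Y$ in the same way, with all $\theta_j=0$. These are Banach spaces with
$$L^1\cap L^2\subset Y\subset X\subset H^{-1},\qquad Y\subset L^{6/5}.$$
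Schwartz functions are dense in both. The operators $U_0(\tau)$, $\tau\ge0$, form a strongly continuous contraction semigroup on $X$, and $\|U_0(\tau)f\|_6\lesssim\tau^{-1}\|f\|_X$.

For $h\in L^2$ with $\|h\|_{L^{3/2,\infty}}\le1$, set $h_k=h\mathbf 1_{\{2^{-4k-4}<|h|\le2^{-4k}\}}$ for $k\in\mathbb Z$. Then $h=\sum h_k$ in $L^2$. Since $h_k$ vanishes outside a set of measure $O(2^{6k})$,
$$\|h_k\|_1\lesssim2^{2k},\qquad\|h_k\|_2\lesssim2^{-k}. \tag{5.1}$$
Splitting the sum at $k=n$ gives, for each $n\in\mathbb Z$,
$$h=h'+h'',\qquad\|h'\|_Y\lesssim2^n,\quad\|h'\|_{4/3}\lesssim2^{n/2},\quad\|h''\|_2\lesssim2^{-n}. \tag{5.2}$$

**Lemma 5.1 (bilinear estimates).** Let $f,f_1,f_2\in X$, $h\in L^2\cap L^{3/2,\infty}$, and $t,\tau>0$. Then
$$\|U_0(\tau)f_1\cdot U_0(t)f_2\|_X\le(\tau t)^{-5/8}\|f_1\|_X\|f_2\|_X, \tag{5.3}$$
$$\|U_0(\tau)f\cdot U_0(t)h\|_X\lesssim(\tau t)^{-1/2}\|f\|_X\|h\|_{L^{3/2,\infty}}, \tag{5.4}$$
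$$\|(U_0(t)h)^2\|_X\lesssim t^{-3/4}\|h\|^2_{L^{3/2,\infty}}. \tag{5.5}$$

*Proof.* In Lemma 3.1 we may regard $P$ as a wave of age $\theta_3$ or as a wave of age zero. Taking the better choice,
$$\|P\|_X\le\min\big((\theta_1+\theta_2)^{-3/2}a_1a_2,\ b_1b_2\big)^{2/3}\min\big(\theta_1^{-3/2}a_1b_2,\ \theta_2^{-3/2}a_2b_1\big)^{1/3}. \tag{5.6}$$
The right side is at most the product of the four entries raised to the powers $\frac12,\frac16,\frac16,\frac16$. Thus
$$\|P\|_X\le(\theta_1+\theta_2)^{-3/4}(\theta_1\theta_2)^{-1/4}[g_1][g_2]\le(\theta_1\theta_2)^{-5/8}[g_1][g_2].$$
Representations of $f_1,f_2$ give representations of $U_0(\tau)f_1$ and $U_0(t)f_2$ with ages at least $\tau$ and $t$. These series converge absolutely in $L^6$, so they may be multiplied term by term. This proves (5.3).

Normalize $\|h\|_{L^{3/2,\infty}}=1$. Let $\theta\ge\tau$, $a=\|g\|_1$ and $b=\|g\|_2$. By (5.6) and (5.1),
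$$\|U_0(\theta)g\cdot U_0(t)h_k\|_X\lesssim\tau^{-1/2}a^{1/3}\min\big(t^{-1}a^{2/3}2^k,\ b^{2/3}2^{-k}\big).$$
The sum over $k$ is $O((\tau t)^{-1/2}a^{2/3}b^{1/3})$. This proves (5.4).

Similarly, for $l\ge0$,
$$\|U_0(t)h_{k-l}\cdot U_0(t)h_k\|_X\lesssim t^{-1/2}\min\big(t^{-1}2^{3k-2l},\ 2^{-k}\big).$$
The sum over $k$ is $O(t^{-3/4}2^{-l/2})$. Summing over $l$ proves (5.5). ∎

To control the potential, we use the local norm
$$\|w\|_{\mathcal D}=\|Vw\|_Y+\|w\|_{L^2+L^\infty}.$$
Let $M$ be the Hardy–Littlewood maximal operator on $\mathbb R$.

**Lemma 5.2 (local decay).** We have $\|w\|_{\mathcal D}\lesssim\|w\|_6$. For $f\in X$, $s\in\mathbb R$, and measurable $\omega\ge0$,
$$\|U(\tau)f\|_6\lesssim\tau^{-1}\|f\|_X\qquad(\tau>0), \tag{5.7}$$
$$\int_0^\infty\omega(s+\tau)\|U(\tau)f\|_{\mathcal D}\,d\tau\lesssim M\omega(s)\|f\|_X. \tag{5.8}$$

*Proof.* Let $\Omega_k=\{2^k<|V|\le2^{k+1}\}$ and $m_k=|\Omega_k|$. Then $\sum2^km_k^{2/3}\lesssim\|V\|_{L^{3/2,1}}$. By Hölder's inequality,
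$$\|Vw\|_Y\le\sum_k2^{k+1}[\mathbf 1_{\Omega_k}w]\le\sum_k2^{k+1}\min\big(m_k^{5/6}\|w\|_\infty,\ m_k^{2/3}\|w\|_6,\ m_k^{1/3}\|w\|_2\big).$$
This proves the first claim.

Let $g\in L^1\cap L^2$, with $a=\|g\|_1$ and $b=\|g\|_2$. By (2.1),
$$\|U(\tau)g\|_{\mathcal D}\lesssim\kappa(\tau):=\min(a\tau^{-3/2},b)+\sum_k2^k\min\big(m_k^{5/6}a\tau^{-3/2},\ m_k^{1/3}b\big).$$
Since $\int_0^\infty\min(A\tau^{-3/2},B)\,d\tau=3A^{2/3}B^{1/3}$, we have $\int_0^\infty\kappa\lesssim[g]$. The function $\kappa$ is nonincreasing. Hence $\kappa(\tau+\theta)\le\kappa(\tau)$ for $\theta\ge0$, and $\int_0^\infty\omega(s+\tau)\kappa(\tau)\,d\tau\lesssim M\omega(s)[g]$. Summing over a representation of $g\in Y$, we get
$$\int_0^\infty\omega(s+\tau)\|U(\tau+\theta)g\|_{\mathcal D}\,d\tau\lesssim M\omega(s)\|g\|_Y\qquad(\theta\ge0). \tag{5.9}$$
The same argument for $U_0$, with $\omega=1$, gives
$$\int_0^\infty\|VU_0(\sigma)g\|_Y\,d\sigma\lesssim[g]. \tag{5.10}$$

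Now take $f=U_0(\theta)g$ and apply (2.5). Estimates (2.1) and (5.10) give (5.7), and estimates (5.9) and (5.10) give (5.8), with $[g]$ on the right in both cases. For general $f$, sum over a representation. For fixed $\tau>0$ all these sums and integrals converge in $L^6$, where $\|\cdot\|_{\mathcal D}$ is continuous. ∎

Combining (5.7) with Hölder's inequality gives
$$\|U(\tau)f\|_4\lesssim\tau^{-3/4}\|f\|_X^{3/4}\|f\|_2^{1/4}. \tag{5.11}$$

**Proposition 5.3.** Let $v_0\in L^2$ and $G\in L^1(0,T;X\cap L^2)$, with $P_cv_0=v_0$ and $P_cG=G$. Let $v$ solve $i\partial_tv=Hv+G$, $v(0)=v_0$. With time norms over $(0,T)$,
$$\|v\|_{L^{4/3,\infty}\mathcal D}+\|v^2\|^{1/2}_{L^{4/3,\infty}X}\lesssim\|v_0\|_{L^{3/2,\infty}}+\|G\|_{L^{4/3,\infty}X}, \tag{5.12}$$
$$\|v\|_{L^1\mathcal D}+\|v^2\|^{1/2}_{L^1(X\cap L^2)}\lesssim\|v_0\|_\cap+\|G\|_{L^{4/3,\infty}X}+\|G\|_{L^1(X\cap L^2)}. \tag{5.13}$$

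*Proof. Step 1: the local norms.* Let $v_1(t)=\int_0^tU(t-s)G(s)\,ds$. By (5.8), for $\omega\ge0$,
$$\int_0^T\omega(t)\|v_1(t)\|_{\mathcal D}\,dt\lesssim\int_0^TM\omega(s)\|G(s)\|_X\,ds .$$
Since $M$ is bounded on $L^{4,1}$ and on $L^\infty$, duality gives
$$\|v_1\|_{L^{4/3,\infty}\mathcal D}\lesssim\|G\|_{L^{4/3,\infty}X},\qquad\|v_1\|_{L^1\mathcal D}\lesssim\|G\|_{L^1X}.$$

For the linear part, (5.8) gives $\|U(t)v_0\|_{L^1\mathcal D}\lesssim\|v_0\|_\cap$. If $\|v_0\|_{L^{3/2,\infty}}=1$, split $v_0$ as in (5.2). Then $\|U(t)h'\|_{L^1\mathcal D}\lesssim2^n$, and $\|U(t)h''\|_{L^2\mathcal D}\lesssim2^{-n}$ by (2.2). Choosing $2^{3n}\approx\lambda^{-1}$,
$$|\{t:\|U(t)v_0\|_{\mathcal D}>\lambda\}|\lesssim2^n\lambda^{-1}+2^{-2n}\lambda^{-2}\lesssim\lambda^{-4/3}.$$
This proves the $\mathcal D$ bounds in (5.12) and (5.13).

*Step 2: the square in $X$.* Let $F=Vv+G$ and $\phi=\|F\|_X\mathbf 1_{(0,T)}$. By Step 1, the right side of (5.12) controls $\|\phi\|_{L^{4/3,\infty}}$, and the right side of (5.13) controls $\|\phi\|_1$.

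Put $\eta=\|v_0\|_{L^{3/2,\infty}}$. Squaring (2.4) and applying Lemma 5.1 gives
$$\|v(t)^2\|_X\lesssim\eta^2t^{-3/4}+\eta\,t^{-1/2}\,(t_+^{-1/2}*\phi)+(t_+^{-5/8}*\phi)^2. \tag{5.14}$$

To justify this, fix $t$ at which the right side is finite. Apply $U_0(\delta)$, $\delta>0$, to the integral in (2.4). That integral then converges absolutely in $L^6$, and the square may be expanded, with $U_0(\delta)F$ in place of $F$. As $\delta\to0$, the expansion converges in $X$ by Lemma 5.1 and dominated convergence. The square converges to $v(t)^2$ in $L^1$, because the integral in (2.4) is an $L^2$ function.

By HLS, the two convolutions in (5.14) lie in $L^{4,\infty}$ and $L^{8/3,\infty}$, respectively. Each term of (5.14) therefore lies in $L^{4/3,\infty}$, and (5.12) follows.

For the $L^1X$ bound, (5.12) handles $t\le1$. For $t\ge1$, use only (5.3):
$$\|v(t)^2\|_X\le\big(t^{-5/8}\|v_0\|_X+t_+^{-5/8}*\phi\big)^2 .$$
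Since $\phi\in L^1\cap L^{4/3,\infty}\subset L^{8/7}$, HLS places the convolution in $L^2$. This gives the required bound.

*Step 3: the square in $L^2$.* Use (2.2) on $(0,1)$ and (5.11) on $(1,\infty)$ to get $\|U(t)f\|_{L^2(0,\infty;L^4)}\lesssim\|f\|_{X\cap L^2}$. Minkowski's inequality then bounds $\|v^2\|_{L^1L^2}^{1/2}=\|v\|_{L^2L^4}$ as claimed. ∎

## 6. Proof of Theorem 2

For $T<T^*$ let $N(T)=\|u^2\|_{L^{4/3,\infty}(0,T;X)}$. We have
$$\|u^2\|_X\le\|u\|_2^{4/3}\|u\|_4^{2/3}\in L^4_{\rm loc}([0,T^*)).$$
Thus $N$ is finite and continuous, with $N(0+)=0$. Estimate (5.12) with $G=u^2$ gives $N\lesssim(\varepsilon+N)^2$. Hence $N(T)\lesssim\varepsilon^2$ for all $T<T^*$.

Next let $Q=\|u\|_{L^{8/5,\infty}(0,T;L^4)}$, which is finite by the local theory. Apply (5.2) to $u_0/\varepsilon$, using (2.1) for $h'$ and (2.2) for $h''$. Choosing $2^n\approx\lambda^{-2/5}$,
$$|\{t:\|U(t)u_0\|_4>\varepsilon\lambda\}|\lesssim(2^{n/2}/\lambda)^{4/3}+(2^{-n}/\lambda)^{8/3}\lesssim\lambda^{-8/5}.$$
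By (5.11), the $L^4_x$ norm of the Duhamel term is at most a constant times
$$t_+^{-3/4}*\big(\|u^2\|_X^{3/4}\|u\|_4^{1/2}\big).$$
The function in parentheses has $L^{8/7,\infty}$ norm $O(N^{3/4}Q^{1/2})$, since $\frac9{16}+\frac5{16}=\frac78$. By HLS, $Q\lesssim\varepsilon+\varepsilon^{3/2}Q^{1/2}$, so $Q\lesssim\varepsilon$.

Finally, $\frac12$ is the midpoint of $\frac58$ and $\frac38$. Interpolation in time and (2.2) give
$$\|u^2\|_{L^1L^2}=\|u\|^2_{L^2L^4}\lesssim Q\,\|u\|_{L^{8/3}L^4}\lesssim\varepsilon\big(\|u_0\|_2+\|u^2\|_{L^1L^2}\big).$$
Absorbing the last term gives $\|u^2\|_{L^1(0,T;L^2)}\lesssim\varepsilon\|u_0\|_2$, uniformly in $T<T^*$. Thus $\|u(t)\|_2\le2\|u_0\|_2$, $T^*=\infty$, and $e^{itH}u(t)$ converges in $L^2$. ∎

**Remark 6.1.** Let $V=0$, $p>3/2$, and $N\ge0$. Smallness in $L^p\cap H^N$ does not imply global existence with $\|u(t)\|_2\le2\|u_0\|_2$.

Suppose it did. The scaling $\lambda^2u(\lambda^2t,\lambda x)$, with $\lambda\to0$, would give the same conclusion for all Schwartz data. The solution with data $\zeta u_0$ would then be an entire $L^2$-valued function of $\zeta$ of linear growth, hence linear in $\zeta$. But its $\zeta^2$ coefficient is $-itu_0^2+o(t)$ as $t\to0$, which is nonzero when $u_0\ne0$.

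## 7. Proof of Theorem 3

**Construction of $\Phi$.** The space $\mathcal A=L^1\cap H^2$ is an algebra. The set $\Sigma=\{m\cdot E:|m|\ge2\}\subset(-\infty,0)$ has no finite accumulation point, and by (1.2) it misses the spectrum of $H$. Thus $R(\lambda)=(H-\lambda)^{-1}$ is bounded from $L^2$ to $H^2$, uniformly for $\lambda\in\Sigma$.

The identity $R(\lambda)g=(-\Delta-\lambda)^{-1}(g-VR(\lambda)g)$ gives
$$\|R(\lambda)g\|_1\le|\lambda|^{-1}\big(\|g\|_1+\|V\|_2\|R(\lambda)g\|_2\big).$$
Hence $R(\lambda)$ is uniformly bounded on $\mathcal A$ for $\lambda\in\Sigma$. Likewise $\varphi_j=-(-\Delta-E_j)^{-1}V\varphi_j\in\mathcal A$.

Set $\Phi_{e_j}=\varphi_j$ for the unit multi-indices $e_j$. For $|m|\ge2$, set
$$\Phi_m=-R(m\cdot E)\sum_{m'+m''=m}\Phi_{m'}\Phi_{m''},$$
where $m',m''\ne0$. The numbers $c_l=\sum_{|m|=l}\|\Phi_m\|_{\mathcal A}$ satisfy $c_l\le K\sum_{0<i<l}c_ic_{l-i}$ for $l\ge2$, with some $K\ge1$. Comparison with the Catalan numbers gives $c_l\le(4Kc_1)^l$. Thus $\Phi(z)=\sum z^m\Phi_m$ converges in $\mathcal A$ for small $z$, and
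$$\sum_jE_jz_j\partial_j\Phi=H\Phi+\Phi^2. \tag{7.1}$$
This says that $\Phi(e^{-itE}z)$ solves the equation.

**Decomposition of the solution.** Let $\Pi g=(\int g\varphi_j)_{j}$. Since $\Pi\Phi(z)=z+O(|z|^2)$, the map $\Pi\Phi$ is invertible near $0$. As long as $\|u(t)\|_2$ is below a small fixed constant, we can therefore write
$$u=\Phi(z(t))+v,\qquad\Pi v=0,$$
with $z\in C^1$. Put $\mu_j=i\dot z_j-E_jz_j$. By (7.1),
$$i\partial_tv=Hv+G,\qquad G=v^2+2\Phi(z)v-\sum_j\mu_j\partial_j\Phi(z).$$

Since $\Pi v=0$ for all $t$, we have $\Pi G=0$. The matrix $(\Pi\partial_j\Phi)_j$ is $I+O(|z|)$, and $\Pi$ is bounded on $X\subset H^{-1}$. Also $\|\Phi(z)v\|_\cap\lesssim|z|\,\|v\|_{L^2+L^\infty}$. It follows that
$$|\mu|+\|G-v^2\|_\cap\lesssim\|v^2\|_X+|z|\,\|v\|_{\mathcal D}. \tag{7.2}$$

**Bootstrap.** Let $\varepsilon=\|u_0\|_\cap$, so that $|z(0)|+\|v(0)\|_\cap\lesssim\varepsilon$. With norms over $(0,T)$, define
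$$N(T)=\|G\|_{L^{4/3,\infty}X}+\|G\|_{L^1(X\cap L^2)}+\|\mu\|_{L^1}.$$
As in Section 6, $N$ is continuous and $N(0+)=0$. Duhamel's formula gives $|z(t)|+\|v(t)\|_2\lesssim\varepsilon+N$ on $[0,T]$. Proposition 5.3 and (7.2) give $N\lesssim(\varepsilon+N)^2$.

Hence $N\lesssim\varepsilon^2$ and $\|u(t)\|_2\lesssim\varepsilon$. The solution and the decomposition therefore persist for all time. Since $\mu\in L^1$ and $G\in L^1L^2$, the limits $z_+=\lim e^{itE}z(t)$ and $v_+=\lim e^{itH}v(t)$ exist. ∎

## 8. Proof of Theorem 4

Let $\rho=(1+t+|x|^2)^{1/2}$ and $\mathcal L=i\partial_t+H$. If $u$ solves (1.3) and $\phi\in C^1_tL^2\cap C_tH^2$, then
$$i\frac d{dt}\int u\phi\,dx=\int|u|^2\phi\,dx+\int u\,\mathcal L\phi\,dx. \tag{8.1}$$
We will show that $\iint|u|^2/\rho$ is bounded a priori. We then show that the outgoing radiation makes it grow like $\varepsilon^2\log t$.

### Step 1: a positive zero-energy solution

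Since $V\in L^1\cap L^2$, the operator $\mathcal K=(-\Delta)^{-1}V$ is compact from $L^\infty$ to $C_0$, by Arzelà–Ascoli. If $g\in L^\infty$ and $g+\mathcal Kg=0$, then $Vg\in L^1$. Hence $(1+|x|)^{-s}g\in L^2$ for $s>1/2$, and $g=0$ by (R).

By the Fredholm alternative, $h+\mathcal Kh=1$ has a real continuous solution. It satisfies $\Delta h=Vh\in L^1\cap L^2$, $\nabla h\in L^2$, and $h\to1$ at infinity.

Its negative part $h_-$ is a compactly supported $H^1$ function. Testing $\Delta h=Vh$ against it gives $\int|\nabla h_-|^2+Vh_-^2=0$. Since $H\ge0$ has trivial kernel, $h_-=0$. The Harnack inequality for Kato-class potentials [AS] then gives $h>0$ everywhere. Thus
$$h\approx1,\qquad\nabla h\in L^2,\qquad\mathcal L(h\psi)=h(i\partial_t-\Delta)\psi-2\nabla h\cdot\nabla\psi. \tag{8.2}$$

### Step 2: a free solution with positive real part

Let $\mathcal E(\zeta)=\int_0^\zeta e^{-w^2}dw$. We claim that, in the sector $|\arg\zeta|\le\pi/4$,
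$$\operatorname{Re}\mathcal E(\zeta)\approx|\mathcal E(\zeta)|\approx\min(|\zeta|,1),\qquad|(\mathcal E(\zeta)/\zeta)'|\lesssim(1+|\zeta|)^{-1}. \tag{8.3}$$
Near $0$ we have $\mathcal E(\zeta)=\zeta+O(\zeta^3)$. At infinity in the sector,
$$\Big|\frac{\sqrt\pi}2-\mathcal E(\zeta)\Big|=\Big|\int_0^\infty e^{-(\zeta+s)^2}ds\Big|\le\frac1{2\operatorname{Re}\zeta}.$$
On the two boundary rays, positivity of the Fresnel integrals gives
$$\operatorname{Re}\mathcal E(\zeta)=2^{-1/2}\int_0^{|\zeta|}(\cos s^2+\sin s^2)\,ds>0\qquad(\zeta\ne0).$$
The minimum principle gives $\operatorname{Re}\mathcal E>0$ inside the sector, and the first part of (8.3) follows. The second part follows from $|e^{-\zeta^2}|\le1$ there.

For $t\ge0$ define
$$\phi_0(t,x)=\frac1{|x|}\,\mathcal E\Big(\frac{|x|}{2\sqrt{1-it}}\Big).$$
This function is smooth. It is a radial solution of the heat equation evaluated at the complex time $1-it$, so $(i\partial_t-\Delta)\phi_0=0$. By (8.3),
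$$\operatorname{Re}\phi_0\approx|\phi_0|\approx\rho^{-1},\qquad|\nabla\phi_0|\lesssim\langle t\rangle^{-1/2}\rho^{-1}. \tag{8.4}$$

### Step 3: an a priori bound

We claim that if $L\ge1$, $T^*>e^{4L}$ and $\|u(0)\|_1\le1$, then
$$\iint_{t\ge0,\ \rho\le e^L}\frac{|u|^2}{\rho}\,dx\,dt\le C_0, \tag{8.5}$$
where $C_0$ depends only on $V$.

Fix a smooth $\eta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $\eta\ge0$ and $\eta''$ is bounded, $(\eta')^2\lesssim\eta$. Put $\chi=\eta(L^{-1}\log\rho)$. Then
$$|\nabla\chi^2|\lesssim\chi L^{-1}\rho^{-1},\qquad|\partial_t\chi^2|+|\Delta\chi^2|\lesssim\chi L^{-1}\rho^{-2}.$$
Take $\phi=\chi^2h\phi_0$, which vanishes for $t\ge e^{4L}$. By (8.2), (8.4) and $\rho\ge\langle t\rangle^{1/2}$,
$$|\mathcal L\phi|\lesssim\chi\,g,\qquad g=\langle t\rangle^{-1/2}\big(L^{-1}\rho^{-2}+|\nabla h|\rho^{-1}\big)\mathbf 1_{\rho\le e^{2L}} .$$
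Moreover,
$$\iint\rho\,g^2\lesssim\frac1{L^2}\int_0^{e^{4L}}\frac{dt}{\langle t\rangle}\int_{|x|\le e^{2L}}\frac{dx}{(1+|x|)^3}+\|\nabla h\|_2^2\int_0^\infty\frac{dt}{\langle t\rangle^{3/2}}\lesssim1 .$$

Let $I=\iint\chi^2|u|^2\rho^{-1}$, which is finite. Integrate (8.1) over $[0,e^{4L}]$ and take real parts. Cauchy–Schwarz gives
$$I\lesssim\|u(0)\|_1+\iint\chi|u|g\lesssim1+I^{1/2}.$$
This proves (8.5).

### Step 4: the radiation persists

From now on constants may depend on $f$. Let $f^\sharp\ne0$ be as in (2.6). Choose $\beta\in C_c^\infty$ with $\int f^\sharp\beta=1$. For $t\ge1$ set
$$\psi=t^{-3/2}e^{-i|x|^2/4t}\beta(x/t),\qquad J(t)=\int u\psi\,dx .$$
A direct computation gives
$$\mathcal L\psi=-t^{-7/2}e^{-i|x|^2/4t}(\Delta\beta)(x/t)+V\psi .$$
Thus $\|\psi\|_\infty+\|\mathcal L\psi\|_2\lesssim t^{-3/2}$ and $\|\psi\|_2=\|\beta\|_2$.

Choose $K\ge1$ so that $\rho\le Kt$ on the support of $\psi$, and let $m(t)=\int_{\rho\le Kt}|u|^2dx$. By Cauchy–Schwarz and (8.1),
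$$|J|\lesssim m^{1/2},\qquad|J'|\lesssim t^{-3/2}(m+m^{1/2}). \tag{8.6}$$

Let $T_0=\varepsilon^{-3}$. For small $\varepsilon$, (2.3) gives $T_0<T^*$ and $\|u(T_0)-\varepsilon e^{-iT_0H}f\|_2\lesssim\varepsilon^{5/4}$. By (2.6),
$$J(T_0)=\varepsilon(1+o(1))\qquad(\varepsilon\to0).$$

Suppose that $T^*>e^{4L}$ and $T_1:=e^L/K>T_0$. By (8.5),
$$\int_{T_0}^{T_1}m(t)\,\frac{dt}t\le KC_0. \tag{8.7}$$
Combining (8.6), (8.7) and Cauchy–Schwarz,
$$\int_{T_0}^{T_1}|J'|\,dt\lesssim T_0^{-1/2}+\Big(\int_{T_0}^\infty t^{-2}dt\Big)^{1/2}\lesssim\varepsilon^{3/2}.$$
For $\varepsilon$ small, independently of $L$, we conclude that $|J|\ge\varepsilon/2$ on $[T_0,T_1]$. Hence $m\gtrsim\varepsilon^2$ there, and (8.7) gives $\varepsilon^2\log(T_1/T_0)\lesssim1$. Therefore $L\lesssim\varepsilon^{-2}$. This bound is trivially true if $T_1\le T_0$.

Thus every $L\ge1$ with $e^{4L}<T^*$ satisfies $L\lesssim\varepsilon^{-2}$, which proves $T^*\le\exp(C\varepsilon^{-2})$. By the local theory, $\|u(t)\|_2\to\infty$ as $t\to T^*$. ∎

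## References

[AS] M. Aizenman, B. Simon, *Brownian motion and Harnack inequality for Schrödinger operators*, Comm. Pure Appl. Math. 35 (1982).

[BBC] I. Bejenaru, V. Borges, T. Chan, *Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D*, arXiv:2610.22237.

[BG] M. Beceanu, M. Goldberg, *Schrödinger dispersive estimates for a scaling-critical class of potentials*, Comm. Math. Phys. 314 (2012); arXiv:1009.5285.

[GH] J. Ginibre, N. Hayashi, *Almost global existence of small solutions to quadratic nonlinear Schrödinger equations in three space dimensions*, Math. Z. 219 (1995).

[GHW] P. Germain, Z. Hani, S. Walsh, *Nonlinear resonances with a potential: multilinear estimates and an application to NLS*, IMRN (2015); arXiv:1303.4354.

[GMS] P. Germain, N. Masmoudi, J. Shatah, *Global solutions for 3D quadratic Schrödinger equations*, IMRN (2009).

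[HMN] N. Hayashi, T. Mizumachi, P. I. Naumkin, *Time decay of small solutions to quadratic nonlinear Schrödinger equations in 3D*, Differential Integral Equations 16 (2003).

[II] M. Ikeda, T. Inui, *Small data blow-up of $L^2$ or $H^1$-solution for the semilinear Schrödinger equation without gauge invariance*, J. Evol. Equ. 15 (2015).

[IW] M. Ikeda, Y. Wakasugi, *Small-data blow-up of $L^2$-solution for the nonlinear Schrödinger equation without gauge invariance*, Differential Integral Equations 26 (2013).

[KMM] M. Kawamoto, S. Masaki, H. Miyazaki, *Global well-posedness and scattering in weighted space for nonlinear Schrödinger equations below the Strauss exponent without gauge-invariance*, Math. Ann. 392 (2025); correction, arXiv:2606.16263.

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[L] T. Léger, *Global existence and scattering for quadratic NLS with potential in 3D*, Anal. PDE 14 (2021); arXiv:1804.09865.

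[PS] F. Pusateri, A. Soffer, *Bilinear estimates in the presence of a large potential and a critical NLS in 3d*, arXiv:2003.00312.

[SW] A. Soffer, M. I. Weinstein, *Multichannel nonlinear scattering for nonintegrable equations*, Comm. Math. Phys. 133 (1990).

[W] F. B. Weissler, *Existence and non-existence of global solutions for a semilinear heat equation*, Israel J. Math. 38 (1981).

[Y] K. Yajima, *The $W^{k,p}$-continuity of wave operators for Schrödinger operators*, J. Math. Soc. Japan 47 (1995).

[YZ] B. Yordanov, Q. S. Zhang, *Finite-time blowup for wave equations with a potential*, SIAM J. Math. Anal. 36 (2005).
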